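\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\bz}{\bar z}

\title{Period constraints, modulational dichotomies,\\ and covering stability of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pogan, Scheel and Zumbrun showed that Floquet modulation releases the integral
constraints which may stabilize a periodic pattern within its own period.
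Carrying this mechanism over to the area functional, we prove that a parabolic
branched minimal surface in $\R^n$ or in a flat torus, of any genus and
codimension, is stable on all finite covers if and only if it is holomorphic for
a constant orthogonal complex structure. This settles the higher-genus case of
the Bernstein problem for covering stable surfaces of finite total curvature,
solved by Micallef in genus zero and by Fraser and Schoen in genus one. For
compact surfaces we obtain a modulational dichotomy: either the surface is
holomorphic, or a translation mode becomes unstable at arbitrarily small Floquet
exponents. In genus zero no cover is needed. In particular, every stable entire
two-dimensional minimal graph in $\R^n$ is holomorphic.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the stability of two-dimensional minimal surfaces of
arbitrary codimension in Euclidean spaces and flat tori. Our aims are (i) to
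identify the surfaces that remain stable on passing to finite covers, and (ii) to
explain why this property is so much more rigid than stability itself.

A complete oriented stable minimal surface in $\R^3$ is a plane
\cite{dCP,FCS,P}. In higher codimension every holomorphic curve is stable, by
Wirtinger's inequality, and the corresponding Bernstein problem asks whether
there are other examples. Micallef \cite{M1} showed that there are none among
oriented parabolic surfaces in $\R^4$, among compact oriented surfaces in flat
four-tori, or among complete surfaces of genus zero and finite total curvature in
$\R^n$. He later treated hyperelliptic surfaces in flat tori \cite{M2}. In
general, however, other examples do exist. Arezzo and Micallef \cite{AM} found
stable non-holomorphic surfaces of genus $g\ge4$ in flat tori, and Arezzo,
Micallef and Pirola \cite{AMP} found complete ones of finite total curvature in
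Euclidean spaces of high dimension.

Holomorphic curves have the further property that all of their covers are stable.
Fraser and Schoen \cite{FS} call a surface \emph{covering stable} if every finite
cover is stable. They proved that a complete oriented covering stable surface of
genus one and finite total curvature in $\R^n$ is holomorphic. Their argument
uses Atiyah's classification of vector bundles on elliptic curves, as Micallef's
uses the splitting of bundles on the sphere. It leaves open the case of genus two
and higher, where no such classification is available. These are the strongest
results on the problem known to us.

A clue comes from pattern formation. For gradient systems with conservation laws,
Pogan, Scheel and Zumbrun \cite{PSZ} observed that a periodic pattern may be
stable within its period only because perturbations satisfy finitely many
integral constraints. By Sylvester's law of inertia, the negative directions of
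the unconstrained Hessian are then carried by a finite-dimensional Jacobian.
Conjugation by a Floquet exponential removes the constraints, and these
directions reappear as sideband instabilities. They call the resulting
alternative a \emph{modulational dichotomy}.

Here we show that the same mechanism governs minimal surfaces. The constraints
say that a variation of $dF$ has no periods. The unconstrained Hessian has a
negative direction whenever the surface is not holomorphic, and this direction
can be chosen with a period matrix of rank one, so that a single Floquet exponent
releases it. No structure theory of vector bundles is needed. Our main result,
Theorem \ref{main}, is that {\it a parabolic minimal surface in $\R^n$ or in a
flat torus is covering stable if and only if it is holomorphic.} There is no
restriction on the genus, the codimension, the number of ends or the total
curvature, and cyclic covers suffice.

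For compact surfaces the instability is of sideband type, and the Morse index of
the homology covers grows at least in proportion to their degree; see Theorem
\ref{sideband}. Among the consequences are the theorem of Fraser and Schoen in
every genus, Corollary \ref{ftc}; a sharper form in genus one, where one double
cover suffices, Corollary \ref{genusone}; Micallef's genus zero theorem without
finite total curvature, and with it a Bernstein theorem for entire graphs,
Corollary \ref{planar}; and rigidity theorems for periodic surfaces and for
multiples of area-minimizing surfaces, Corollaries \ref{periodic} and
\ref{multiples}.

Several ingredients are borrowed. The decomposition \eqref{split} of the Hessian
is a form of Micallef's complexified stability inequality \cite{M1}; related
formulas appear in \cite{EM,MSS}. Covers and flat line bundles are used in
\cite{FS}, and Markovi\'c \cite{Ma} used covers of large degree to destabilize
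minimal surfaces in products of hyperbolic surfaces. The cut-off at a pole in
Lemma \ref{pole} is a classical Schiffer variation. What is new is the choice of
test field, together with the Floquet character that makes it globally defined.

\subsection{Discussion and open problems}
Three questions remain. First, our proof does not bound the degree of the first
unstable unbranched cover in terms of the genus, except in genus zero and one.
If branching is allowed, degree $g+1$ suffices; see Section \ref{s:mult}. Second,
we do not know whether a periodic surface in $\R^n$ with compact quotient of
genus $g$ must be holomorphic if it is merely stable. We prove this when the
period lattice has the maximal rank $2g$. Third, our method gives no information
on general complete surfaces of hyperbolic type.

\section{Preliminaries: the second variation and its period constraints}

\subsection{Conformal minimal immersions}
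Throughout, $\Sigma$ is a connected Riemann surface and
$F:\Sigma\to\R^n/\Lambda$ is a nonconstant conformal harmonic map, that is, a
branched minimal immersion. Here $\Lambda\subset\R^n$ is a discrete subgroup,
possibly trivial. A dot denotes the complex \emph{bilinear} product on $\C^n$,
and $|\cdot|$ is the Hermitian norm. In a local coordinate $z=x+iy$, the vector
$F_z$ is holomorphic and
\begin{equation}\label{null}
F_z\cdot F_z=0,\qquad F_z\cdot F_{zz}=0 .
\end{equation}
Away from the isolated branch points we put $e:=F_z/|F_z|$. A change of
coordinate multiplies $e$ by a unimodular scalar. Unless otherwise indicated,
integrals are taken with respect to $dx\,dy$, and they are independent of the
coordinate.

We call $F$ \emph{holomorphic} if $dF$ takes values in a linear subspace
$P\subset\R^n$ and is complex linear for some orthogonal complex structure $J$ on
$P$. The following criterion is standard.

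\begin{lemma}\label{iso}
$F$ is holomorphic if and only if $F_z(p)\cdot F_z(p')=0$ for all
$p,p'\in\Sigma$.
\end{lemma}

\begin{proof}
If $F$ is holomorphic, then $F_z$ lies in the $i$-eigenspace of $J$, on which the
bilinear product vanishes. Conversely, suppose that the product vanishes on the
complex span $U$ of the vectors $F_z(p)$. Then $U$ and $\bar U$ are
Hermitian-orthogonal. Hence $J(u+\bar u):=iu-i\bar u$ defines an orthogonal
complex structure on $P:=\{u+\bar u:u\in U\}$, for which $dF$ is complex linear.
\end{proof}

For a constant vector $a$, the form $(F_z\cdot a)\,dz$ is holomorphic on
$\Sigma$. Thus $F$ fails to be holomorphic exactly when the following holds for
some point $p$, with $z$ a coordinate near $p$ such that $z(p)=0$:
\begin{equation}\label{h1}\tag{H1}
\text{The vector $a:=F_z(p)$ satisfies $e\cdot a\neq0$ almost everywhere on
$\Sigma$.}
\end{equation}
We then denote by $D$ a coordinate disc centered at $p$ whose closure lies in the
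chart. It may be taken as small as we like.

\subsection{The unconstrained Hessian}
For a compactly supported $\C^n$-valued one-form
$\theta=\theta'dz+\theta''d\bz$, define the Hermitian form
\begin{equation}\label{A}
A(\theta):=2\int_\Sigma\Big(|\theta'|^2+|\theta''|^2-2|e\cdot\theta'|^2
-2|\bar e\cdot\theta''|^2\Big).
\end{equation}
The area element of a map $G$ is
$2\big(|G_z|^4-|G_z\cdot G_z|^2\big)^{1/2}dx\,dy$. If $dG=dF+t\theta$ with
$\theta$ real, then $G_z\cdot G_z=2tF_z\cdot\theta'+O(t^2)$ by \eqref{null}. Away
from branch points, the coefficient of $t^2$ in the area element is therefore
$2|\theta'|^2-4|e\cdot\theta'|^2$. Since $\theta''=\overline{\theta'}$, the form
$A(\theta)$ is the second derivative of area. For complex $\theta$, the
parallelogram law gives
$A(\theta)=A(\operatorname{Re}\theta)+A(\operatorname{Im}\theta)$.

The second variation of area in the direction of a compactly supported field
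$V:\Sigma\to\C^n$ is thus
\[
Q(V):=A(dV).
\]
We call $F$ \emph{stable} if $Q\ge0$. Its \emph{index} is $\sigma_-(Q)$, where
$\sigma_-$ denotes the supremum of the dimensions of the subspaces on which a
form is negative definite. These are the usual notions. Indeed, $Q$ is continuous
in the Dirichlet norm and points have zero capacity, so we may require $V$ to
vanish near the branch points. For such fields $Q(V)$ depends only on the normal
part $V^\perp$, since $F$ is critical for area.

Rearranging \eqref{A} and using $dz\wedge d\bz=-2i\,dx\wedge dy$, we find
\begin{equation}\label{split}
A(\theta)=A^\sharp(\theta)+i\int_\Sigma\sum_{j=1}^n\theta_j\wedge\bar\theta_j,
\qquad
A^\sharp(\theta):=4\int_\Sigma\Big(|\theta''|^2-|\bar e\cdot\theta''|^2
-|e\cdot\theta'|^2\Big).
\end{equation}
Note that $|\theta''|^2-|\bar e\cdot\theta''|^2$ is the squared distance from
$\theta''$ to the line $\C F_z$.

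\subsection{Sylvester's law and the period Jacobian}
In this subsection $\Sigma$ is compact, and we regard $A$ as a form on closed
one-forms. Then $Q$ is the restriction of $A$ to the subspace defined by the
finitely many constraints
\[
[\theta]=0\quad\text{in } H^1(\Sigma;\C^n).
\]
The following nondegeneracy hypothesis serves only to interpret our results. None
of the instability statements depends on it.
\begin{equation}\label{h2}\tag{H2}
\text{Each class $c$ contains a closed form $\theta_c$ that is $A$-orthogonal to
all exact forms.}
\end{equation}
The value $W(c):=A(\theta_c)$ does not depend on the choice of $\theta_c$. It is
the Hessian of area with respect to the periods after relaxation of the surface,
and it plays the role of the Jacobian relating constraints and Lagrange
multipliers in \cite[Section 2.2]{PSZ}.

\begin{proposition}\label{syl}
Assume \eqref{h2}. If $\theta=\theta_c+dV$, then $A(\theta)=W(c)+Q(V)$.
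Consequently,
\begin{equation}\label{sig}
\sigma_-(A)=\sigma_-(Q)+\sigma_-(W).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\theta_c$ linearly in $c$. Then $(c,dV)\mapsto\theta_c+dV$ is an
isomorphism onto the closed forms, under which $A$ is block diagonal by
\eqref{h2}. Sylvester's law of inertia gives \eqref{sig}.
\end{proof}

\subsection{Fields with a tangential pole}
All of our negative directions come from one local computation. Assume
\eqref{h1}, and fix $h\in C_c^\infty(D)$ with $h=1$ near $p$.

\begin{lemma}\label{pole}
Let $s$ be meromorphic on an open set, with no poles other than a simple pole at
$p$. Put
\begin{equation}\label{V}
V:=s\,(a-hF_z),
\end{equation}
where $hF_z$ is extended by zero outside $D$. Then $V$ is smooth, and the
integrand of $A^\sharp(dV)$ equals $-4|s_z|^2|e\cdot a|^2$ almost everywhere.
\end{lemma}

\begin{proof}
Near $p$ we have $V=s\,(F_z(p)-F_z)$, which is holomorphic. Elsewhere, $s$ and
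$F_z$ are holomorphic, so that
\[
V_{\bz}=-s\,h_{\bz}F_z,\qquad V_z=s_za-(sh)_zF_z-shF_{zz}.
\]
The first vector lies in $\C F_z$, so
$|V_{\bz}|^2-|\bar e\cdot V_{\bz}|^2=0$. By \eqref{null}, the second satisfies
$e\cdot V_z=s_z\,(e\cdot a)$.
\end{proof}

\begin{remark}
On the sphere there is a meromorphic function with a single simple pole, and
Lemma \ref{pole} gives a destabilizing field at once. On a compact surface of
positive genus every such $s$ has periods. It is these constraints that leave
room for the stable examples of \cite{AM,AMP}.
\end{remark}

\section{Floquet stability and stability of covers}

The group $H:=H_1(\Sigma;\Z)$ is free abelian of at most countable rank. Let
$\Sigma^{\ab}$ be the cover of $\Sigma$ with deck group $H$. We give the group of
characters $\chi:H\to U(1)$ the topology of pointwise convergence. A function $V$
on $\Sigma^{\ab}$ is \emph{$\chi$-automorphic} if $V\circ\gamma=\chi(\gamma)V$
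for all $\gamma\in H$. Equivalently, it is a section of the flat unitary bundle
on $\Sigma$ defined by $\chi$.

A \emph{$\chi$-field} is a smooth $\chi$-automorphic $\C^n$-valued function whose
support lies over a compact subset of $\Sigma$. For such $V$ the integrand of
$A(dV)$ descends to $\Sigma$, and we denote its integral over $\Sigma$ by
$Q_\chi(V)$. The one-form $V\cdot d\bar V$ also descends to $\Sigma$. By Stokes'
theorem the last term in the first formula of \eqref{split} vanishes, so that
\begin{equation}\label{Qchi}
Q_\chi(V)=A^\sharp(dV).
\end{equation}

\begin{definition}
A character $\chi$ is \emph{unstable} if $Q_\chi(V)<0$ for some $\chi$-field $V$.
We write $\cU$ for the set of unstable characters. The map $F$ is \emph{covering
stable} if its lift to every finite cover of $\Sigma$ is stable.
\end{definition}

\begin{lemma}\label{cover}
\begin{enumerate}
\item[(i)] If $\chi\in\cU$ has finite order $k$, then the cyclic cover
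$\Sigma^{\ab}/\ker\chi$, of degree $k$, is unstable.
\item[(ii)] The set $\cU$ is open. If it is nonempty, then for every sufficiently
large $k$ it contains a character with $\chi^k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A $\chi$-field $V$ descends to a compactly supported field on this cover,
with second variation $kQ_\chi(V)$.

(ii) Let $Q_\chi(V)<0$, with $V$ supported over the interior of a compact
connected subsurface $K$. Fix a basis $\{\gamma_j\}$ of $H$. The image of
$H_1(K;\Z)$ lies in the span of finitely many elements
$\gamma_1,\dots,\gamma_N$. Choose closed real one-forms $\alpha_j$ on $\Sigma$
with $\int_{\gamma_i}\alpha_j=\delta_{ij}$.

Suppose that $\chi'(\gamma_j)=e^{it_j}\chi(\gamma_j)$ for $j\le N$, and put
$\alpha:=\sum_{j\le N}t_j\alpha_j$. Over $K$, multiplication by $e^{i\int\alpha}$
turns $V$ into a section $V'$ of the flat bundle of $\chi'$. Extending by zero,
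we obtain a $\chi'$-field with
\[
Q_{\chi'}(V')=A(dV+i\alpha V).
\]
This is negative for small $|t_1|,\dots,|t_N|$, so $\cU$ is open. For the last
claim, let $\chi'(\gamma_j)$ be a $k$-th root of unity nearest to
$\chi(\gamma_j)$ for $j\le N$, and let $\chi'(\gamma_j)=1$ for $j>N$.
\end{proof}

\begin{lemma}\label{lift}
Let $\hat\Sigma\to\Sigma$ be a connected regular cover with deck group $\Z^r$. If
$\chi$ is unstable on $\Sigma$, then its pull-back to $H_1(\hat\Sigma;\Z)$ is
unstable on $\hat\Sigma$.
\end{lemma}

\begin{proof}
By integrating closed one-forms with the appropriate periods, we obtain a smooth
map $\Theta:\hat\Sigma\to\R^r$ with $\Theta\circ m=\Theta+m$ for $m\in\Z^r$. Let
$Q_\chi(V)<0$, and let $\hat V$ be the pull-back of $V$. Take a real
$\rho\in C_c^\infty(\R^r)$ with $\int\rho^2=1$. Then $\rho(\Theta/R)\hat V$ has
compact support in $\hat\Sigma$. Summing over the fibers of the cover, we have
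\[
\sum_{m\in\Z^r}\rho\big((\Theta+m)/R\big)^2=R^r(1+o(1))
\]
uniformly as $R\to\infty$, while the terms containing a derivative of $\rho$
contribute $O(R^{r-1})$. The second variation of $\rho(\Theta/R)\hat V$ is
therefore $R^r\big(Q_\chi(V)+o(1)\big)$, which is negative for large $R$.
\end{proof}

\section{Sideband instability and modulational dichotomies}

\subsection{Compact surfaces}
We begin with the compact case, where the parallel with \cite[Section 5]{PSZ} is
closest. For $\xi\in H^1(\Sigma;\R)$ and $t\in\R$, write $e^{it\xi}$ for the
character $\gamma\mapsto e^{it\xi(\gamma)}$. Let
$\Sigma_k:=\Sigma^{\ab}/kH$ be the $k$-th homology cover, which has degree
$k^{2g}$.

\begin{theorem}\label{sideband}
Let $\Sigma$ be compact of genus $g$, and suppose that $F$ is not holomorphic.
Then there are $\xi\in H^1(\Sigma;\R)$ and $\kappa>0$ with the following
properties, where $a$ is as in \eqref{h1}.
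\begin{enumerate}
\item[(i)] There is a closed form $\theta$ with $[\theta]=ia\otimes\xi$ and
$A(\theta)<0$. If $F$ is stable and \eqref{h2} holds, then $W(a\otimes\xi)<0$.
\item[(ii)] For all small $t\ne0$ there is an $e^{it\xi}$-field $V_t\neq0$,
tending to the translation $a$ as $t\to0$, with
\[
Q_{e^{it\xi}}(V_t)\le-\kappa t^2\int_\Sigma|V_t|^2\,d\mathrm{Area}.
\]
\item[(iii)] The index of $\Sigma_k$ is at least $\kappa k^{2g}$ for all large
$k$, and $\Sigma^{\ab}$ is unstable.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) There is a real harmonic function $u$ on $\Sigma\setminus\{p\}$ such that
$u-\operatorname{Re}(1/z)$ is harmonic near $p$ \cite[Chapter II]{FK}. The form
$du+i*du$ is meromorphic, with a double pole at $p$, no residue, and purely
imaginary periods $i\xi(\gamma)$. Let $s$ denote its local primitives, and fix
one of them, $s_D$, on $D$. Define
\[
\theta:=a\,ds-d\big(s_D\,hF_z\big).
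\]
Locally $\theta=dV$ with $V$ as in \eqref{V}. By Lemma \ref{pole}, $\theta$ is
smooth and closed, and
\[
A^\sharp(\theta)=-4\int_\Sigma|s_z|^2|e\cdot a|^2<0,
\]
where the strict inequality follows from \eqref{h1}.

Every homology class is represented by a cycle avoiding $D$, and there
$\theta=a\,ds$. Hence $[\theta]=ia\otimes\xi$. The wedge integral in
\eqref{split} depends only on this class, and it equals
$|a|^2\int_\Sigma\xi\wedge\xi=0$ because $\xi$ is real. Thus
$A(\theta)=A^\sharp(\theta)<0$. If $Q\ge0$ and \eqref{h2} holds, Proposition
\ref{syl} gives $W(a\otimes\xi)\le A(\theta)<0$.

(ii) Let $\alpha$ be a closed real form representing $\xi$, and write
$\theta=ia\alpha+dY$ with $Y:\Sigma\to\C^n$ smooth. The field
\[
V_t:=e^{it\int\alpha}(a+tY)
\]
is $e^{it\xi}$-automorphic, and
$dV_t=e^{it\int\alpha}\big(t\theta+it^2\alpha Y\big)$. Therefore
\[
Q_{e^{it\xi}}(V_t)=t^2A(\theta)+O(|t|^3),\qquad |V_t|^2=|a|^2+O(|t|),
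\]
which proves (ii).

(iii) By (ii) and Lemma \ref{cover}, $\cU$ is a nonempty open subset of the torus
$U(1)^{2g}$. After decreasing $\kappa$, it contains at least $\kappa k^{2g}$
characters with $\chi^k=1$ for every large $k$. Each of these gives a field on
$\Sigma_k$ with negative second variation. Fields with distinct characters are
$Q$-orthogonal, since $Q$ is invariant under the deck group. This proves the
index bound. Finally, every character pulls back to the trivial one on
$\Sigma^{\ab}$, so this cover is unstable by Lemma \ref{lift}.
\end{proof}

\begin{remark}
By \eqref{sig} and (i), the negative directions of $A$ for a stable
non-holomorphic surface are all accounted for by the finite-dimensional form $W$.
One of them has rank one, so that area as a function of the periods violates the
Legendre--Hadamard condition. This corresponds to ill-posedness of the Whitham
system in \cite{PSZ}. Since $|V_t^\perp|\le|V_t|$, part (ii) bounds the lowest
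Floquet eigenvalue of the Jacobi operator from above by $-\kappa t^2$.
\end{remark}

\subsection{Parabolic surfaces}
We call $\Sigma$ \em{parabolic} \normalfont if, for every compact $K\subset\Sigma$ and
every $\varepsilon>0$, there is a real $\eta\in C_c^\infty(\Sigma)$ with
$\eta=1$ on $K$ and $\int|\nabla\eta|^2<\varepsilon$. Compact surfaces are
included, and so are compact surfaces with finitely many points removed. In this
generality it is convenient to replace the additive periods of the preceding
proof by multiplicative ones.

\begin{proposition}\label{criterion}
Let $\Sigma$ be parabolic and assume \eqref{h1}. Suppose that $s$ is a
$\chi$-automorphic meromorphic function, with a simple pole over $p$ and no other
poles, such that $M:=\sup_{\Sigma\setminus D}|s|<\infty$. Then $\chi$ is
unstable.
\end{proposition}

\begin{proof}
The field $V=s\,(a-hF_z)$ is $\chi$-automorphic, and it is smooth by Lemma
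\ref{pole}. Let $\eta\in C_c^\infty(\Sigma)$ be real and equal to $1$ on
$\bar D$, so that $\eta V$ is a $\chi$-field. On $D$, the integrand of
$A^\sharp(d(\eta V))$ is given by Lemma \ref{pole}. Outside $D$ we have
$(\eta V)_{\bz}=\eta_{\bz}\,s\,a$, so there the integrand is at most
\[
4|\eta_{\bz}|^2|s|^2|a|^2\le M^2|a|^2|\nabla\eta|^2 .
\]
By \eqref{Qchi},
\[
Q_\chi(\eta V)\le M^2|a|^2\int_\Sigma|\nabla\eta|^2-4\int_D|s_z|^2|e\cdot a|^2 .
\]
The last integral is positive by \eqref{h1} and does not depend on $\eta$. By
parabolicity, we can choose $\eta$ so that the right-hand side is negative.
\end{proof}

To produce $s$ we use the \emph{bipolar Green's function}
\cite[Chapter XVI]{G}. For any two distinct points $p,q$ of any Riemann surface,
with centered coordinates $z$ and $w$, there is a real harmonic function $u$ on
$\Sigma\setminus\{p,q\}$ with three properties: $u+\log|z|$ is harmonic near $p$;
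$u-\log|w|$ is harmonic near $q$; and $u$ is bounded outside any pair of
coordinate discs about $p$ and $q$.

\begin{theorem}\label{main}
Let $F:\Sigma\to\R^n/\Lambda$ be a branched minimal immersion of a connected
parabolic Riemann surface. The following are equivalent:
\begin{enumerate}
\item[(a)] $F$ is holomorphic;
\item[(b)] $F$ is covering stable;
\item[(c)] every finite cyclic cover of $\Sigma$, including the trivial one, is
stable;
\item[(d)] $Q_\chi\ge0$ for every character $\chi$.
\end{enumerate}
If $F$ is not holomorphic, then for every sufficiently large $k$ there is an
unstable cyclic cover whose degree divides $k$.
\end{theorem}

\begin{proof}
Assume (a). Pull back the K\"ahler form of $(P,J)$ by the orthogonal projection
$\R^n\to P$. This gives a constant two-form which, by Wirtinger's inequality,
calibrates the lift of $F$ to any cover. Hence (b) holds. Clearly (b) implies
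(c), and (c) implies (d) by Lemma \ref{cover}.

It remains to show that $\cU\neq\emptyset$ when $F$ is not holomorphic; the final
assertion then also follows from Lemma \ref{cover}. Choose $p$ as in \eqref{h1},
a point $q\notin\bar D$, and a bipolar Green's function $u$ for this pair. Put
\[
s:=\exp\Big(u+i\int *du\Big).
\]
The periods of $*du$ around $p$ and $q$ are $-2\pi$ and $2\pi$. Thus $s$ is
single-valued near these points, with a simple pole at $p$ and a simple zero at
$q$. Continuation along a closed curve $\gamma$ multiplies $s$ by
\[
\chi(\gamma):=\exp\Big(i\int_\gamma *du\Big),
\]
which has modulus one and depends only on the class of $\gamma$ in
$H_1(\Sigma;\Z)$. So $s$ is a $\chi$-automorphic meromorphic function, and
$|s|=e^u$ is bounded outside $D$. By Proposition \ref{criterion}, $\chi\in\cU$.
\end{proof}

\section{Examples: applications to Bernstein problems}

\subsection{Finite total curvature and quadratic area growth}

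\begin{corollary}\label{ftc}
Let $\Sigma\to\R^n$ be a complete connected oriented minimal surface that has
finite total curvature, or whose geodesic balls about some point have area
$O(R^2)$. If it is covering stable, then it lies in an even-dimensional affine
subspace and is holomorphic for an orthogonal complex structure on that subspace.
\end{corollary}

\begin{proof}
In the first case $\Sigma$ is conformally a compact surface with finitely many
points removed \cite{CO}. In the second it is parabolic by \cite{CY}. In both
cases Theorem \ref{main} applies.
\end{proof}

\begin{remark}
A nonorientable minimal surface with parabolic orientation cover is never
covering stable. Indeed, the deck involution $\tau$ of that cover is
antiholomorphic and satisfies $F\circ\tau=F$. At an unbranched point $p$, the
vector $F_z(\tau p)$ is therefore a nonzero multiple of $\overline{F_z(p)}$, and
$F_z(p)\cdot F_z(\tau p)\neq0$. By Lemma \ref{iso}, the orientation cover is not
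holomorphic.
\end{remark}

\subsection{Low genus and entire graphs}
In low genus we can say which characters are unstable.

\begin{corollary}\label{planar}
A stable branched minimal immersion of a parabolic Riemann surface of genus zero
into $\R^n$ is holomorphic. In particular, if the graph of a solution
$f:\R^2\to\R^{n-2}$ of the minimal surface system is stable, then it is
holomorphic.
\end{corollary}

\begin{proof}
By Koebe's theorem, a Riemann surface of genus zero is conformally a domain in
the sphere. If $F$ is not holomorphic, a M\"obius transformation with its pole at
$p$ satisfies the hypotheses of Proposition \ref{criterion} with $\chi=1$, so $F$
is unstable. An entire two-dimensional minimal graph, in any codimension, is
conformally equivalent to $\C$ \cite[Theorem 5.1]{O}, and so it is parabolic of
genus zero.
\end{proof}

\begin{corollary}\label{genusone}
Let $\Sigma$ be a compact surface $\bar\Sigma$ of genus one with finitely many
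points removed, and suppose that $F$ is not holomorphic. Then every connected
finite cover of $\bar\Sigma$ of degree at least two restricts to an unstable
cover of $\Sigma$.
\end{corollary}

\begin{proof}
The deck group of such a cover is a nontrivial quotient of $H_1(\bar\Sigma;\Z)$,
so it has a character $\chi\neq1$. By the Riemann--Roch theorem, the flat bundle
of $\chi$ on $\bar\Sigma$ has a nonzero meromorphic section $s$ with at most a
simple pole at $p$ and no other poles. If $s$ had no pole, it would be constant
by the maximum principle, which is impossible for $\chi\ne1$. Proposition
\ref{criterion} now gives a $\chi$-field with $Q_\chi<0$, and this field is
single-valued on the given cover.
\end{proof}

\subsection{Periodic surfaces}
Let $\hat F:\hat\Sigma\to\R^n$ be a connected branched minimal surface. Suppose
that a discrete group $\Lambda\cong\Z^r$ of translations acts on $\hat\Sigma$ by
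biholomorphisms, with $\hat F$ equivariant. Then $\hat F$ induces a map
$F:\Sigma:=\hat\Sigma/\Lambda\to\R^n/\Lambda$. The surface $\hat\Sigma$ need not
be parabolic, even when $\Sigma$ is compact.

\begin{corollary}\label{periodic}
If $\Sigma$ is parabolic and $\hat F$ is covering stable, then $\hat F$ is
holomorphic. If $\Sigma$ is compact of genus $g$ and $r=2g$, then stability of
$\hat F$ alone implies that it is holomorphic.
\end{corollary}

\begin{proof}
If $\hat F$ is not holomorphic, then neither is $F$, and $\Sigma$ has an unstable
character by Theorem \ref{main}. By Lemma \ref{lift} so does $\hat\Sigma$, and by
Lemma \ref{cover} a finite cover of $\hat\Sigma$ is unstable. If $\Sigma$ is
compact and $r=2g$, the surjection $H\to\Lambda$ is an isomorphism. Then
$\hat\Sigma=\Sigma^{\ab}$, and Theorem \ref{sideband}(iii) applies.
\end{proof}

In particular, the stable non-holomorphic surfaces that are obtained in \cite{AM}
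by deforming a curve in its Jacobian lift to unstable surfaces in $\R^{2g}$.

\subsection{Multiples of area-minimizing surfaces}\label{s:mult}
Let $\Sigma$ be a compact surface $\bar\Sigma$ of genus $g$ with finitely many
points removed, possibly none. Suppose that $F$ is proper and is injective
outside a set of measure zero. It then defines an integral current $T$ whose mass
is the area. We call a current \emph{area-minimizing} if its mass cannot be
lowered by adding the boundary of a compactly supported integral current.

\begin{corollary}\label{multiples}
If $(g+1)T$ is area-minimizing, then $F$ is holomorphic.
\end{corollary}

\begin{proof}
Suppose not, and choose $p$ as in \eqref{h1}. By the Riemann--Roch theorem, there
is a nonconstant meromorphic function $f$ on $\bar\Sigma$ whose only pole is at
$p$, of order $m\le g+1$. Let $Z$ be its zero set. On the parabolic surface
$\Sigma\setminus Z$, the function $s=f^{1/m}$ has a simple pole at $p$, is bounded
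away from $p$, and is automorphic for a character with $\chi^m=1$.

By Proposition \ref{criterion} and Lemma \ref{cover}(i), some cover of
$\Sigma\setminus Z$ of degree $k\le m$ is unstable. Choose on it a real, compactly
supported field $V$ with $Q(V)<0$ that vanishes near the branch points of $F$.
For small $t\neq0$, the map $F+tV$ on this cover defines a current $T_t$ that
differs from $kT$ by the boundary of a compactly supported integral current. On
any large compact set, the mass of $T_t$ is at most the area of $F+tV$, which is
less than the mass of $kT$. Hence $T_t+(g+1-k)T$ is a competitor for $(g+1)T$
with smaller mass, a contradiction.
\end{proof}

\section{Discussion}

\subsection{The role of the hypotheses}
Neither hypothesis of Theorem \ref{main} can simply be omitted. The examples of
\cite{AM,AMP} are parabolic and stable, but not holomorphic, so covers are
needed. A sufficiently small disc in any minimal surface is stable and has no
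nontrivial connected covers, so some global condition such as parabolicity is
needed as well.

\subsection{Relation to the dichotomies for periodic patterns}
In the scalar examples of \cite{PSZ}, unconstrained instability follows from
Sturm--Liouville theory, because the translation mode changes sign. In higher
codimension the Jacobi operator acts on a vector bundle and no nodal argument is
available. Lemma \ref{pole} takes its place, and the holomorphic curves are
exactly the surfaces for which that lemma gives no negative direction. Once a
negative direction is known, the two settings behave alike. The constraints may
hide it on the surface itself, but it reappears on cyclic covers of large degree.

\end{document}
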